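\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,fullpage,amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\epsilon}
\newcommand{\E}{\mathbf{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bool}{\{-1,1\}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Av}{\mathsf{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\junta}{\mathcal{J}_k}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
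\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ub}{ub}

\title{Tolerant Junta Testing and the Rank of Disjointness\\
under Product Distributions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A tolerant tester for $k$-juntas must tell functions that are $\eps_1$-close to
some $k$-junta from functions that are $\eps_2$-far from all of them. We give
such a tester for every $\eps_1<\eps_2$, with no relaxation of the junta size.
It makes $\exp(O(k^{1/4}\log^4(k/\eps)))$ queries, where $\eps=\eps_2-\eps_1$.
The best previous bound, due to Chen, Patel and Servedio, has $k^{1/3}$ in the
exponent.

The result has two ingredients. The first is a reduction showing that the query
complexity of the problem is at most polynomial in the approximate rank of set
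disjointness under product distributions. The second is a bound on this rank
whose logarithm depends only polylogarithmically on the error.

We also obtain a tradeoff between tolerance and query complexity. For
$\rho\in(0,1)$, functions that are $\rho\eps/16$-close to a $k$-junta can be
told from those that are $\eps$-far with
$\exp((1+\rho k)^{1/4}\polylog(k/\eps))$ queries.
\end{abstract}

\section{Introduction}\label{sec:intro}

A \emph{$k$-junta} is a function $f\colon\bool^n\to\bool$ whose value is
determined by some $k$ of its inputs. Juntas model data in which only a few
attributes matter, and recognizing them is a basic problem of property testing.
In the standard model this problem is well understood. Fischer et
al.~\cite{FKRSS04} showed that the number of queries need not depend on $n$, and
for a constant distance parameter it is $\Theta(k\log k)$~\cite{Bla09,Sag18}.

Much less is known in the \emph{tolerant} model of Parnas, Ron and
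Rubinfeld~\cite{PRR06}, where the tester must also accept functions that are
only close to a $k$-junta. Blais, Canonne, Eden, Levi and Ron~\cite{BCELR16}
gave a $\poly(k,1/\eps)$-query algorithm that separates functions
$\eps/16$-close to a $k$-junta from functions $\eps$-far from every $4k$-junta.
Without the relaxation from $k$ to $4k$, they separated distance $\rho\eps/16$
from distance $\eps$ using $O\big(\frac{k\log k}{\eps\rho(1-\rho)^k}\big)$
queries. For constant tolerance this is exponential in $k$.

Later work allowed an arbitrary additive gap $\eps$ between the two distances.
De, Mossel and Neeman~\cite{DMN19} used $2^k\poly(k,1/\eps)$ queries, and Iyer,
Tal and Whitmeyer~\cite{ITW21} used $2^{\tilde O(\sqrt{k/\eps})}$. Nadimpalli
and Patel~\cite{NP24}, building on~\cite{CDLNS24}, showed that the non-adaptive
complexity is $2^{\tilde\Theta(\sqrt{k\log(1/\eps)})}$. The best adaptive
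tester, by Chen, Patel and Servedio~\cite{CPS26}, makes
$2^{k^{1/3}\polylog(k/\eps)}$ queries. The best adaptive lower bound is
$k^{\Omega(\log(1/\eps))}$~\cite{CP23,TY26}. As Tal and Yuan~\cite{TY26} point
out, no tester with $\exp(o(k^{1/3}))$ queries was known even for the distances
$0.01$ and $0.49$.

\subsection{Our results}

Our main result lowers the exponent from $1/3$ to $1/4$. We write $\junta$ for
the class of $k$-juntas.

\begin{theorem}\label{thm:main}
There is an algorithm that, on input $k\ge1$ and $\eps\in(0,1/2)$ and with query
access to $f\colon\bool^n\to\bool$, estimates $\dist(f,\junta)$ to within
$\pm\eps$ with probability at least $2/3$. It makes
\[
  \exp\big(O(k^{1/4}\log^4(k/\eps))\big)
\]
queries.
\end{theorem}

Taking $\eps=(\eps_2-\eps_1)/3$ gives a tolerant tester for any
$\eps_1<\eps_2$. It has neither the factor $4$ in the junta size nor the factor
$16$ in the distance of~\cite[Theorem~1.1]{BCELR16}, although unlike that
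algorithm it is not polynomial. Fewer queries suffice when less tolerance is
required.

\begin{theorem}\label{thm:tradeoff}
There is an algorithm that, on input $k\ge1$, $\eps\in(0,1/2)$ and
$\rho\in(0,1)$ and with query access to $f\colon\bool^n\to\bool$, behaves as
follows.
\begin{itemize}
\item If $\dist(f,\junta)\le\rho\eps/16$, it accepts with probability at least
$2/3$.
\item If $\dist(f,\junta)>\eps$, it rejects with probability at least $2/3$.
\end{itemize}
It makes $\exp\big(O((1+\rho k)^{1/4}\log^5(k/\eps))\big)$ queries.
\end{theorem}

This is the guarantee of~\cite[Theorem~1.2]{BCELR16}, whose query complexity is
at least $e^{\rho k}$. Our bound is smaller once $\rho k$ exceeds a suitable
power of $\log(k/\eps)$. Both theorems are derived from the following statement
about matrices.

\begin{theorem}\label{thm:rank}
Let $\mu,\nu$ be distributions on subsets of $[N]$, and let $\eta\in(0,1/2)$.
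There is a real matrix $G$ of rank $\exp\big(O(N^{1/4}\log^4(N/\eta))\big)$ such
that
\[
  \E_{x\sim\mu,\,y\sim\nu}\Big[\big(G(x,y)-\one[x\cap y=\emptyset]\big)^2\Big]
  \le\eta .
\]
\end{theorem}

The closest earlier result is by Bottesch, Gavinsky and Klauck~\cite{BGK15}.
Their Theorem~1 states that, for constant error, the quantum communication
complexity of disjointness under product distributions is
$\tilde\Theta(N^{1/4})$. Acceptance matrices of short quantum protocols have low
rank, so for constant $\eta$ the exponent $1/4$ is theirs. Our reduction needs
$\eta$ to be inverse polynomial in $N$, and distributional error cannot be
reduced by repetition. We therefore prove Theorem~\ref{thm:rank} from scratch,
by a different argument. For the classical communication complexity under
product distributions, see~\cite{BFS86,BGK15,HMST26}.

\begin{remark}[What remains open]
One would like a tester with $\poly(k)$ queries for every constant gap, or a
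proof that none exists. We obtain neither. Any improvement of
Theorem~\ref{thm:rank} for inverse-polynomial $\eta$ would carry over to our
tester unchanged. However, a rank bound of $\exp(N^{o(1)})$ would settle a
long-standing problem. An Arthur--Merlin protocol of cost $c$ for the inner
product on $s$ bits yields a union of $N=2^{O(c)}$ rectangles that agrees with
it on $99\%$ of the inputs. The complement of this union is a disjointness
matrix under a product distribution, whereas approximating the inner product in
mean square requires rank $\Omega(2^s)$. Hence $c=\omega(\log s)$ would follow,
and no such bound is known for an explicit function (see~\cite{Wat26}).
\end{remark}

\begin{remark}[Running time]
We count only queries. Our algorithms enumerate all candidate sets, so their
running time is exponential in $k$.
\end{remark}

\subsection{Overview and techniques}

As in~\cite{FKRSS04,Bla09,BCELR16}, we first split the variables at random into
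$\ell=\poly(k/\eps)$ parts. For a set $S$ of parts, let $\Av_Sf$ be the average
of $f$ over the variables outside these parts. The task becomes that of
estimating the maximum of $\norm{\Av_Sf}_1$ over $|S|\le k$. Each single value
is easy to estimate, but there are exponentially many of them.

\paragraph{Eliminating half of the candidates.}
We maintain a pool of candidates $S$. In each round we sample $m$ of them and
use the sample to compute an upper bound on $\norm{\Av_Sf}_1$ for \emph{every}
$S$. The bound comes from subtracting from $f$ a linear combination of known
functions that $\Av_S$ annihilates. It is always valid. We show that it is
nearly tight for most of the pool, provided the functions $\Av_Sf$ and certain
variants lie close to a subspace of dimension somewhat smaller than $m$. Half of
the pool can then be discarded, and $O(k\log\ell)$ rounds suffice. The algorithm
never has to find the subspace.

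The annihilated functions are obtained by sorting Fourier sets according to
their first part outside $S$, as in Razborov's proof of Bazzi's
theorem~\cite{Raz09}. The low-dimensional subspace comes from
Theorem~\ref{thm:rank}: $\Av_S$ keeps exactly the Fourier sets that are disjoint
from the other parts, and the pool is independent of a Fourier set drawn from
the spectrum of $f$.

\paragraph{Guessing a common element.}
To prove Theorem~\ref{thm:rank}, we construct a matrix $P$ of quasi-polynomial
rank with entries in $[0,1]$. It vanishes on disjoint pairs and is
$\Omega(1/\sqrt N)$ on almost all intersecting pairs. One can think of $P(x,y)$
as the probability that a cheap procedure guesses an element of $x\cap y$. A
Chebyshev polynomial of degree about $N^{1/4}$ in $P$ then approximates
disjointness.

To build $P$, we partition the pairs into rectangles. For each rectangle we
record the vector that says how often each element is the smallest common one,
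and we choose the partition that nearly maximizes the sum of the Euclidean norms
of these vectors. This sum is at least $1/\sqrt N$ times the weight of the
intersecting pairs. Maximality means that no large set of rows or columns has an
atypical vector. From this we deduce that the natural guesses of the row and of
the column overlap for almost all pairs. The moment argument in this last step
adapts the positivity technique of Kelley and Meka~\cite{KM23} and of Kelley,
Lovett and Meka~\cite{KLM24}.

\subsection{Organization of the paper}

Section~\ref{sec:prelim} fixes notation, and Section~\ref{sec:parts} removes the
dependence on $n$. Theorem~\ref{thm:rank} is proved in Section~\ref{sec:rank},
Theorem~\ref{thm:main} in Section~\ref{sec:tester}, and
Theorem~\ref{thm:tradeoff} in Section~\ref{sec:tradeoff}.

\section{Preliminaries}\label{sec:prelim}

We write $\dist(f,g)=\Pr_z[f(z)\ne g(z)]$ for uniform $z\in\bool^n$, and
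$\dist(f,\junta)=\min_{g\in\junta}\dist(f,g)$. Norms $\norm{\cdot}_p$ of
functions on $\bool^n$ refer to the uniform measure. For vectors and tensors,
$\norm{\cdot}$ is the Euclidean norm and $\norm{\cdot}_1$ is the sum of the
absolute values of the entries. Logarithms are binary. The Fourier expansion of
$f$ is $\sum_{U\subseteq[n]}\hat f(U)\chi_U$.

\begin{definition}[Averaging over parts]
Let $I_1,\dots,I_\ell\subseteq[n]$ be disjoint sets, called \emph{parts}. They
may be empty and need not cover $[n]$. For $S\subseteq[\ell]$, let
$\phi(S)=\bigcup_{i\in S}I_i$. Let $\Av_Sf$ be obtained by averaging $f$ over
the variables in $\phi([\ell]\setminus S)$, and set
\[
  d(S)=\tfrac12\big(1-\norm{\Av_Sf}_1\big).
\]
\end{definition}

The closest Boolean function to $f$ that ignores the variables in
$\phi([\ell]\setminus S)$ is the sign of $\Av_Sf$, and its distance from $f$ is
$d(S)$ (see~\cite{DMN19,ITW21}). In particular, $d$ does not increase when $S$
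grows.

For $T\subseteq[\ell]$, let $f_T$ be the sum of the terms $\hat f(U)\chi_U$ for
which $\{i:I_i\cap U\ne\emptyset\}=T$. The functions $f_T$ are orthogonal,
$\mu_f(T)=\norm{f_T}_2^2$ is a probability distribution, and
\begin{equation}\label{eq:multiplier}
  \Av_Sf=\sum_{T\subseteq S}f_T .
\end{equation}
Since $1-|t|\le1-t^2\le2(1-|t|)$ on $[-1,1]$, we have
\begin{equation}\label{eq:influence}
  2d(S)\le\Pr_{T\sim\mu_f}[T\not\subseteq S]\le4d(S).
\end{equation}

\begin{fact}\label{fact:cheb}
For $\zeta,\eta\in(0,1/2]$ there is a real polynomial $q$ of degree
$O(\zeta^{-1/2}\log(1/\eta))$ such that $q(0)=1$, $|q|\le1$ on $[0,1]$, and
$|q|\le\eta$ on $[\zeta,1]$.
\end{fact}

Indeed, take
$q(t)=C\big(\frac{1+\zeta-2t}{1-\zeta}\big)/C\big(\frac{1+\zeta}{1-\zeta}\big)$,
where $C$ is the Chebyshev polynomial of degree
$\lceil\zeta^{-1/2}\ln(2/\eta)\rceil$.

\section{From $n$ variables to $\poly(k/\eps)$ parts}\label{sec:parts}

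We need a random partition to preserve the distance up to an \emph{additive}
error. A statement of this kind appears in~\cite{Zha19}. We include a short
proof using low-degree influences, in the spirit of~\cite{DMN19,ITW21}.

\begin{lemma}\label{lem:parts}
Let $\eps\in(0,1/2)$ and $\ell=\lceil10^5k^6/\eps^8\rceil$. Place each variable
independently in one of $\ell$ parts chosen uniformly, and let
$d^*=\min_{|S|\le k}d(S)$. Then $d^*\le\dist(f,\junta)$ always holds, and
$d^*\ge\dist(f,\junta)-\eps$ with probability at least $19/20$.
\end{lemma}

\begin{proof}
The first claim holds because any $k$ variables lie in at most $k$ parts.

For the second, draw $U\subseteq[n]$ with probability $\hat f(U)^2$, and let
$p_i=\Pr[i\in U,\ |U|\le k]$. Then $\sum_ip_i\le k$. Set
$\theta=\eps^4/(50k^2)$ and $H=\{i:p_i\ge\theta\}$, so that $|H|\le k/\theta$.
Let $W_j=\sum_{i\in I_j\setminus H}p_i$. Consider three properties of the
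partition.
\begin{enumerate}
\item No part contains two elements of $H$. This fails with probability at most
$|H|^2/(2\ell)\le1/80$.
\item $\Pr_U[\,|U|>k\text{ and $U$ meets at most $k$ parts}\,]\le\eps^2$. Any
$k+1$ variables have a collision with probability at most $k^2/\ell$. By
Markov's inequality, this property fails with probability at most
$k^2/(\ell\eps^2)\le10^{-5}$.
\item $\sum_jW_j^2\le\eps^4/k$. The left side has expectation at most
$\theta k+k^2/\ell$, so this fails with probability at most $1/50+10^{-5}$.
\end{enumerate}
With probability at least $19/20$ all three hold. Assume so, let $|S|\le k$, and
put $K=H\cap\phi(S)$. By the first property, $|K|\le k$. Let $g$ be the average
of $f$ over the variables outside $K$. By the other two properties and
Cauchy--Schwarz,
\[
  \norm{\Av_Sf-g}_2^2=\Pr[U\subseteq\phi(S),\ U\not\subseteq K]
  \le\eps^2+\sum_{j\in S}W_j\le2\eps^2 .
\]
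Thus $d(S)\ge\frac12(1-\norm{g}_1)-\eps\ge\dist(f,\junta)-\eps$.
\end{proof}

\section{Approximating disjointness under a product distribution}\label{sec:rank}

Throughout this section, $x\sim\mu$ and $y\sim\nu$ are independent subsets of
$[N]$. Rows and columns of matrices are indexed by the supports of $\mu$ and
$\nu$. We set $L=\log(N/\eta)$ and $\delta_0=1/4000$. Our goal is the following
proposition.

\begin{proposition}\label{prop:guess}
For $\eta\in(0,1/2)$ there is a matrix $P$ with entries in $[0,1]$ and rank
$\exp(O(L^3))$ that vanishes on disjoint pairs and satisfies
\[
  \Pr\Big[x\cap y\ne\emptyset\ \text{ and }\ P(x,y)<\tfrac1{34\sqrt N}\Big]
  \le\eta .
\]
\end{proposition}

\subsection{Inner products of spread random vectors}

Fix a unit vector $u\in\R^N$, an even integer $p\ge2$ and a number
$\Lambda\ge1$. Put $r=1000p$ and $M=\lceil(N\Lambda)^r/\delta_0\rceil$.

\begin{definition}
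Let $a$ be a random vector with nonnegative entries on a finite probability
space. We call $a$ \emph{spread on an event $\cE$} if
\begin{enumerate}
\item $\ip au=1$ and $\norm a_1\le\Lambda$ throughout $\cE$; and
\item $\norm{\E[a\mid\cS]}\le1+\delta_0$ for every event $\cS\subseteq\cE$ with
$\Pr[\cS]\ge1/M$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:moment}
If $a$ is spread on $\cE$, then
$\norm{\E[\one_\cE\,(a-u)^{\otimes p}]}\le19^{-p}$.
\end{lemma}

\begin{proof}
Every event $\cS\subseteq\cE$, whether small or large, satisfies
$\norm{\E[\one_\cS a]}\le(1+\delta_0)\Pr[\cS]+\Lambda/M$. Let $g$ be a random
variable taking values in $[0,b]$ on $\cE$. Integrating over its level sets
gives
\[
  \norm{\E[\one_\cE\,g\,a]}\le(1+\delta_0)\E[\one_\cE\,g]+b\Lambda/M .
\]
Let $m_j=\E[\one_\cE\,a^{\otimes j}]$. Apply this inequality with
$g=a(i_1)\cdots a(i_j)$ and $b=\Lambda^j$, and take the Euclidean norm over all
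$(i_1,\dots,i_j)$. For $j<r$ we get
\[
  \norm{m_{j+1}}\le(1+\delta_0)\norm{m_j}+N^{j/2}\Lambda^{j+1}/M
  \le(1+\delta_0)\norm{m_j}+\delta_0 .
\]
Since $\norm{m_0}\le1$, induction yields $\norm{m_r}\le(1+2\delta_0)^r$, and so
$\norm{m_r}^2\le e^{4\delta_0r}=e^p$.

Let $\tilde m_j=\E[\one_\cE\,(a-u)^{\otimes j}]$, and let $(a',\cE')$ be an
independent copy of $(a,\cE)$. When both events occur,
$\ip a{a'}=1+\ip{a-u}{a'-u}$. Therefore
\[
  \norm{m_r}^2=\E\big[\one_\cE\one_{\cE'}\ip a{a'}^r\big]
  =\sum_{j=0}^r\binom rj\norm{\tilde m_j}^2
  \ge\Big(\frac rp\Big)^p\norm{\tilde m_p}^2 .
\]
Hence $\norm{\tilde m_p}\le(e/1000)^{p/2}\le19^{-p}$.
\end{proof}

\begin{lemma}\label{lem:mixing}
Let $(a,\cE)$ and $(b,\cE')$ be independent, with $a$ spread on $\cE$ and $b$
spread on $\cE'$. Let $Q\subseteq[N]$ satisfy $\sum_{i\in Q}u(i)^2\ge1/2$. Then
\[
  \Pr\Big[\cE,\ \cE',\ \sum_{i\in Q}a(i)b(i)<\tfrac14\Big]\le2^{-p}.
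\]
\end{lemma}

\begin{proof}
Let $\Pi$ project onto the coordinates in $Q$, and write $\tilde a=a-u$ and
$\tilde b=b-u$. Then
\[
  \sum_{i\in Q}a(i)b(i)-\norm{\Pi u}^2
  =\ip{\tilde a}{\Pi u}+\ip{\tilde b}{\Pi u}+\ip{\Pi\tilde a}{\tilde b}.
\]
By independence and Lemma~\ref{lem:moment},
\[
  \E\big[\one_\cE\one_{\cE'}\ip{\Pi\tilde a}{\tilde b}^p\big]
  =\big\langle\Pi^{\otimes p}\,\E[\one_\cE\tilde a^{\otimes p}],\
   \E[\one_{\cE'}\tilde b^{\otimes p}]\big\rangle\le19^{-2p}.
\]
In the same way, each of the other two terms has $p$-th moment at most $19^{-p}$
on $\cE\cap\cE'$. As $p$ is even, the sum of the three terms, restricted to this
event, has $L^p$ norm at most $2/19+1/19^2<1/8$. The event in the lemma forces
this sum to have absolute value at least $1/4$. Markov's inequality finishes the
proof.
\end{proof}

\subsection{Guessing a common element}

We first find a matrix that does well on average against a given weight
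function.

\begin{lemma}\label{lem:weak}
Let $\omega(x,y)\in[0,1]$ vanish on disjoint pairs, and suppose
$\E[\omega]\ge\eta$, where $\eta\in(0,1/2)$. There is a matrix $P$ with entries
in $[0,1]$ and rank $\exp(O(L^3))$ that vanishes on disjoint pairs and satisfies
\[
  \E[\omega P]\ge\frac{\E[\omega]}{8\sqrt N}.
\]
\end{lemma}

\begin{proof}
Set $s_0=\eta/(100\sqrt N)$ and $\Lambda=100/s_0$. Let $p$ be the least even
integer with $2^p\ge10^6/s_0$. These determine $M$ as in the previous
subsection, and $\log M=O(L^2)$. Define $\kappa>0$ by
$(M+1)^\kappa=1+\delta_0/100$.

\paragraph{Choosing a partition.}
For an intersecting pair, let $\iota=\iota(x,y)$ be the smallest element of
$x\cap y$. For a rectangle $R$, that is, a set of rows times a set of columns,
define $w_R\in\R^N$ by
\[
  w_R(i)=\E\big[\omega\cdot\one_R\cdot\one[\iota=i]\big].
\]
For a partition $\cR$ of all pairs into rectangles, let
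$\Psi(\cR)=\sum_{R\in\cR}\norm{w_R}$. We always have $\Psi(\cR)\le\E[\omega]$,
and the partition with a single rectangle has value at least
$\E[\omega]/\sqrt N$.

Fix a partition $\cR$ maximizing $\Psi(\cR)/|\cR|^\kappa$, and write
$\Psi=\Psi(\cR)$. Comparison with the single rectangle gives
\begin{equation}\label{eq:size}
  \Psi\ge\E[\omega]/\sqrt N
  \qquad\text{and}\qquad
  \log|\cR|\le\frac{\log\sqrt N}{\kappa}=O(L^3).
\end{equation}
Moreover, if $\cR'$ arises by splitting each rectangle of $\cR$ into at most
$M+1$ rectangles, then
\begin{equation}\label{eq:stable}
  \Psi(\cR')\le(1+\delta_0/100)\,\Psi .
\end{equation}
Call $R\in\cR$ \emph{heavy} if $\norm{w_R}>s_0\Pr[R]$. The remaining rectangles
contribute at most $s_0\le\Psi/100$ to $\Psi$.

\paragraph{A tilted distribution on a heavy rectangle.}
Let $R=X\times Y$ be heavy, and let $\mu_R,\nu_R$ be $\mu,\nu$ conditioned on
$X,Y$. Put $u=w_R/\norm{w_R}$ and $s=\norm{w_R}/\Pr[R]>s_0$. On the intersecting
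pairs of $R$ define
\[
  \sigma(x,y)=\mu_R(x)\,\nu_R(y)\,\omega(x,y)\,u(\iota(x,y))/s .
\]
Then $\sigma(\iota=i)=u(i)^2$, so $\sigma$ is a probability distribution. Denote
its marginals by $\sigma_1$ and $\sigma_2$, and define
\[
  a_x(i)=\frac{\sigma(\iota=i\mid x)}{u(i)},\qquad
  b_y(i)=\frac{\sigma(\iota=i\mid y)}{u(i)} .
\]
These are taken to be zero if $u(i)=0$ or if the conditioning event has
probability zero. The vector $a_x$ is supported on $x$, and $\ip{a_x}u=1$
whenever $\sigma_1(x)>0$. From the definitions,
\begin{equation}\label{eq:rows}
  \sigma_1(x)\,a_x(i)=\frac{\mu_R(x)}{s}\,
  \E_{y\sim\nu_R}\big[\omega\cdot\one[\iota=i]\big],
  \qquad
  w_{\cS\times Y}=\norm{w_R}\sum_{x\in\cS}\sigma_1(x)\,a_x
  \quad(\cS\subseteq X).
\end{equation}
Call a row \emph{thin} if $\sigma_1(x)<\mu_R(x)/100$. The thin rows have
$\sigma_1$-measure at most $1/100$. By~\eqref{eq:rows}, all other rows satisfy
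$\norm{a_x}_1\le100/s\le\Lambda$. The same definitions and facts apply to
columns.

\paragraph{Most rows and columns are spread.}
Starting from the rows of $R$ that are not thin, repeatedly remove a set $\cS$
with $\sigma_1(\cS)\ge1/M$ and
$\norm{\E_{x\sim\sigma_1}[a_x\mid\cS]}>1+\delta_0$, until there is none. At most
$M$ sets are removed. Let $t_R$ be their total $\sigma_1$-measure, and let
$\cE_R$ be the set of non-thin rows that remain. By construction, the random
vector $a_x$ with $x\sim\sigma_1$ is spread on $\cE_R$.

Split $R$ into the rectangles $\cS\times Y$, one for each removed set, and one
further rectangle $R_0$ containing all other rows. By~\eqref{eq:rows},
\[
  \norm{w_{\cS\times Y}}\ge(1+\delta_0)\,\sigma_1(\cS)\norm{w_R},
  \qquad
  \norm{w_{R_0}}\ge\ip{w_{R_0}}{u}=(1-t_R)\norm{w_R}.
\]
So the split increases $\Psi$ by at least $\delta_0t_R\norm{w_R}$. Splitting all
heavy rectangles at once and using~\eqref{eq:stable}, we obtain
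$\sum_Rt_R\norm{w_R}\le\Psi/100$.

Define $t'_R$ and $\cE'_R$ in the same way for the columns. Then also
$\sum_Rt'_R\norm{w_R}\le\Psi/100$. Call a heavy rectangle \emph{good} if
$t_R+t'_R\le1/10$. The heavy rectangles that are not good contribute at most
$\Psi/5$, and hence
\begin{equation}\label{eq:good}
  \sum_{R\text{ good}}\norm{w_R}\ge\tfrac34\Psi .
\end{equation}

\paragraph{Defining $P$.}
Outside the good rectangles let $P=0$. On a good rectangle let
\[
  P(x,y)=\frac12\sum_{i\in y}a_x(i)u(i)+\frac12\sum_{i\in x}b_y(i)u(i).
\]
Each of the two sums lies in $[0,1]$, and only indices $i\in x\cap y$ contribute
to it. So $P$ has entries in $[0,1]$ and vanishes on disjoint pairs. On each
rectangle it has rank at most $2N$. By~\eqref{eq:size}, its total rank is at
most $2N|\cR|=\exp(O(L^3))$.

Fix a good rectangle $R$. Let $u_0>0$ be a median of $u(\iota)$ under $\sigma$,
and let $Q=\{i:u(i)\ge u_0\}$. Thus $\sum_{i\in Q}u(i)^2\ge1/2$ and
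$\sigma(u(\iota)\le u_0)\ge1/2$. By the AM--GM inequality, and keeping only the
diagonal terms in the product of the two sums,
\begin{equation}\label{eq:amgm}
  P(x,y)\ge\Big(\sum_ia_x(i)b_y(i)u(i)^2\Big)^{1/2}
  \ge u_0\Big(\sum_{i\in Q}a_x(i)b_y(i)\Big)^{1/2}.
\end{equation}
On $\cE_R\times\cE'_R$ no row or column is thin, so there
\[
  \sigma(x,y)\le\mu_R(x)\nu_R(y)/s\le10^4\sigma_1(x)\sigma_2(y)/s_0 .
\]
Apply Lemma~\ref{lem:mixing} to independent $x\sim\sigma_1$ and
$y\sim\sigma_2$. It shows that the pairs in $\cE_R\times\cE'_R$ with
$\sum_{i\in Q}a_x(i)b_y(i)<1/4$ have $\sigma$-measure at most
$10^4\cdot2^{-p}/s_0\le1/100$. The pairs outside $\cE_R\times\cE'_R$ have
$\sigma$-measure at most $1/10+2/100$. By~\eqref{eq:amgm}, it follows that
$P\ge u_0/2\ge u(\iota)/2$ with $\sigma$-probability at least
$\frac12-\frac{13}{100}>\frac13$. Consequently
\[
  \E[\omega P\one_R]\ge\norm{w_R}\cdot\E_\sigma\big[P/u(\iota)\big]
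  \ge\norm{w_R}/6 .
\]
Summing over the good rectangles and using~\eqref{eq:good}
and~\eqref{eq:size} gives $\E[\omega P]\ge\Psi/8\ge\E[\omega]/(8\sqrt N)$.
\end{proof}

We pass from the average to almost all pairs by boosting with exponential
weights~\cite{FS97}.

\begin{proof}[Proof of Proposition~\ref{prop:guess}]
Let $\tau=\lceil32\sqrt N\ln(1/\eta)\rceil\le34\sqrt N\ln(1/\eta)$. We construct
matrices $P_1,\dots,P_\tau$ in turn. Given the first $t$ of them, let
\[
  \omega_t=\one[x\cap y\ne\emptyset]\cdot\exp(-P_1-\dots-P_t).
\]
If $\E[\omega_t]<\eta^2$, set $P_{t+1}=0$. Otherwise, obtain $P_{t+1}$ from
Lemma~\ref{lem:weak} applied to $\omega_t$ and $\eta^2$. In the latter case,
since $e^{-z}\le1-z/2$ on $[0,1]$,
\[
  \E[\omega_{t+1}]\le\Big(1-\frac1{16\sqrt N}\Big)\E[\omega_t].
\]
Thus $\E[\omega_\tau]\le\eta^2$.

Let $P=(P_1+\dots+P_\tau)/\tau$. It has entries in $[0,1]$, vanishes on disjoint
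pairs, and has rank $\exp(O(L^3))$. An intersecting pair with
$P<1/(34\sqrt N)$ has $\tau P<\ln(1/\eta)$, and so $\omega_\tau>\eta$. By
Markov's inequality such pairs have measure at most $\eta$.
\end{proof}

\subsection{From guessing to low rank}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
Take $P$ from Proposition~\ref{prop:guess} with error $\eta/2$. Take $q$ from
Fact~\ref{fact:cheb} with $\zeta=1/(34\sqrt N)$ and error $\eta/2$, and set
$G(x,y)=q(P(x,y))$. Then $G=1$ on disjoint pairs. On intersecting pairs we have
$|G|\le\eta/2$, except on a set of measure at most $\eta/2$, where $|G|\le1$.
The mean squared error is therefore at most $\eta$. Rank is submultiplicative
under entrywise products, so
\[
  \rank G\le(1+\rank P)^{\deg q}=\exp\big(O(N^{1/4}L^4)\big).\qedhere
\]
\end{proof}

For juntas we need a version that depends on the size of the sets and not on the
size of the universe.

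\begin{corollary}\label{cor:contain}
There is a function $\Gamma(k,\eta)=\exp\big(O(k^{1/4}\log^4(k/\eta))\big)$,
with positive integer values, for which the following holds. Let
$\eta\in(0,1/2)$, and let $T,S$ be independent random subsets of $[\ell]$ with
$|S|\le k$. Then some matrix $G$ of rank at most $\Gamma(k,\eta)$ satisfies
$\E\big[(G(T,S)-\one[T\subseteq S])^2\big]\le\eta$.
\end{corollary}

\begin{proof}
We group the rows $T$ into classes. As long as some set $S'$ of size at most $k$
contains unassigned rows of total probability at least $\eta/2$, put these rows
in a new class. This creates at most $2/\eta$ classes. On the rows left
unassigned, let $G=0$. For every column, this contributes error less than
$\eta/2$.

A row $T$ in the class of $S'$ is a subset of $S'$. Hence $T\subseteq S$ if and
only if $T$ is disjoint from $S'\setminus S$. On this class, apply
Theorem~\ref{thm:rank} with universe $S'$ and error $\eta/2$ to the conditional
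law of $T$ and the law of $S'\setminus S$. Stacking the resulting matrices gives
$G$.
\end{proof}

\section{Estimating the distance by eliminating candidates}\label{sec:tester}

In this section the parts $I_1,\dots,I_\ell$ are fixed, and we prove the
following.

\begin{proposition}\label{prop:estimate}
Given the parts, $k\ge1$ and $\eps\in(0,1/2)$, Algorithm~\ref{alg:main}
estimates $\max_{|S|\le k}\norm{\Av_Sf}_1$ to within $\pm\eps$ with probability
at least $19/20$. It makes $\exp\big(O(k^{1/4}\log^4(k\ell/\eps))\big)$ queries.
\end{proposition}

\subsection{An upper bound for all candidates at once}

We begin with a variant of the principle that random columns approximately span
a matrix of low approximate rank (compare~\cite{FKV04}). We need the
coefficients to be bounded.

\begin{lemma}\label{lem:columns}
Let $\eta\in(0,1)$, and let $\xi,\xi_1,\dots,\xi_m$ be independent and
identically distributed vectors of norm at most $1$ in a finite-dimensional
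Euclidean space. Suppose that the mean squared distance from $\xi$ to some
subspace of dimension at most $\Gamma$ is at most $\eta$, where $\Gamma\ge1$ is
an integer. If $m\ge\Gamma/\eta^2$, then
\[
  \E\Big[\min_{c\in[-1,1]^m}\Big\lVert\xi-\sum_jc_j\xi_j\Big\rVert^2\Big]
  \le3\eta .
\]
\end{lemma}

\begin{proof}
Let $C=\E[\xi\xi^\top]$. By the hypothesis and the variational characterization
of eigenvalues, all eigenvalues of $C$ beyond the $\Gamma$ largest sum to at
most $\eta$. Let $\theta=\eta/\Gamma$, and let $\Pi$ project onto the
eigenspaces with eigenvalue at least $\theta$. Then
$\E\norm{\xi-\Pi\xi}^2\le\Gamma\theta+\eta=2\eta$.

Let $C^+$ be the inverse of $C$ on the range of $\Pi$, and zero on its
orthogonal complement. Set $c_j=\ip{\xi_j}{C^+\xi}/m$. Then
$|c_j|\le1/(m\theta)\le\eta<1$. Conditioned on $\xi$, the vector
$\sum_jc_j\xi_j$ has mean $CC^+\xi=\Pi\xi$. Its variance is at most
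\[
  \frac1m\,\E_{\xi_1}\big[\ip{\xi_1}{C^+\xi}^2\big]
  =\frac1m\ip\xi{C^+\xi}\le\frac1{m\theta}\le\eta .
\]
Adding the squared bias and the variance proves the lemma.
\end{proof}

For $S\subseteq[\ell]$ and $i\in[\ell]$, let $S^{(i)}=S\cup\{i,\dots,\ell\}$.
Let $D_i=\mathrm{Id}-\Av_{[\ell]\setminus\{i\}}$. By~\eqref{eq:multiplier},
$D_i$ is the orthogonal projection that keeps the components $f_T$ with
$i\in T$. Likewise $\Av_{S^{(i)}}$ keeps those with $T\cap[i-1]\subseteq S$.
Sorting the sets $T\not\subseteq S$ by the smallest element of $T\setminus S$
gives
\begin{equation}\label{eq:first}
  \Av_Sf=f-\sum_{i\notin S}D_i\Av_{S^{(i)}}f .
\end{equation}
We replace the functions on the right by combinations of a few fixed ones. Given
sets $S_1,\dots,S_m$ and coefficients $c\in[-1,1]^{\ell\times m}$, define
\[
  h_c=f-\sum_{i=1}^\ell\sum_{j=1}^mc_{ij}\,D_i\Av_{S_j^{(i)}}f,
  \qquad
  \ub(S)=\min\big\{\norm{h_c}_1:\ c_{ij}=0\text{ whenever }i\in S\big\}.
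\]

\begin{lemma}\label{lem:certificate}
\leavevmode
\begin{enumerate}
\item For all $S,S_1,\dots,S_m$ we have $\ub(S)\ge\norm{\Av_Sf}_1$.
\item Let $S,S_1,\dots,S_m$ be drawn independently from any one distribution on
sets of size at most $k$. If $\eta\in(0,1/2)$ and $m\ge\Gamma(k,\eta)/\eta^2$,
then
\[
  \E\big[\ub(S)-\norm{\Av_Sf}_1\big]\le\ell\sqrt{3\eta}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For $i\notin S$ we have $\Av_SD_i=0$. So $\Av_Sh_c=\Av_Sf$ for every $c$ allowed
in the definition of $\ub(S)$. Averaging does not increase the $L^1$ norm, which
gives the first item.

For the second, fix $i$. Apply Corollary~\ref{cor:contain} to $T\cap[i-1]$,
where $T\sim\mu_f$, and to $S$, and let $G$ be the resulting matrix. As $S$
varies, the functions $\sum_TG(T\cap[i-1],S)f_T$ stay in a subspace of dimension
at most $\Gamma(k,\eta)$. By orthogonality of the $f_T$, their mean squared
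distance from
\[
  \Av_{S^{(i)}}f=\sum_T\one[T\cap[i-1]\subseteq S]\,f_T
\]
is at most $\eta$. Lemma~\ref{lem:columns} therefore provides coefficients
$c_{i1},\dots,c_{im}\in[-1,1]$, depending on $S,S_1,\dots,S_m$, such that
\[
  e_i=\Av_{S^{(i)}}f-\sum_jc_{ij}\Av_{S_j^{(i)}}f
  \qquad\text{satisfies}\qquad\E\norm{e_i}_2^2\le3\eta .
\]
Use these coefficients for $i\notin S$, and use zero for $i\in S$.
By~\eqref{eq:first}, $h_c-\Av_Sf=\sum_{i\notin S}D_ie_i$. Hence
$\ub(S)-\norm{\Av_Sf}_1\le\sum_{i=1}^\ell\norm{e_i}_2$, and we take
expectations.
\end{proof}

\begin{lemma}\label{lem:sampling}
Given $S_1,\dots,S_m$ and $\gamma,\delta\in(0,1)$, one can use
$\poly(\ell,m,1/\gamma,\log(1/\delta))$ queries to estimate all the numbers
$\norm{\Av_{S_j}f}_1$ and all the numbers $\ub(S)$, $S\subseteq[\ell]$. With
probability at least $1-\delta$, every estimate is within $\pm\gamma$ of its
target.
\end{lemma}

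\begin{proof}
Note that
$D_i\Av_{S_j^{(i)}}f=\Av_{S_j^{(i)}}f-\Av_{S_j^{(i)}\setminus\{i\}}f$ is bounded
by $2$. So $|h_c|\le1+2\ell m$. Also, moving each coefficient by at most
$\gamma/(16\ell m)$ changes $h_c$ by at most $\gamma/8$ at every point. A grid
of this fineness in $[-1,1]^{\ell\times m}$ has
$\exp(O(\ell m\log(2\ell m/\gamma)))$ points.

Draw polynomially many uniform points $z\in\bool^n$. By Hoeffding's inequality
and a union bound, the following holds with probability $1-\delta/2$: the
empirical means of all $|\Av_{S_j}f|$, and of $|h_c|$ for all grid points $c$,
are within $\gamma/4$ of their expectations. The empirical mean of $|h_c|$ is
then within $\gamma/2$ of $\norm{h_c}_1$ for every $c$.

It remains to evaluate, at each sample point $z$, at most $(2\ell+1)m$ functions
of the form $\Av_Bf$. We average $f$ over polynomially many random resamplings
of the variables in $\phi([\ell]\setminus B)$. With probability $1-\delta/2$,
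all these values are accurate to within $\gamma/(8\ell m)$. This adds an error
of at most $\gamma/4$ to each empirical mean. Finally, $\ub(S)$ is estimated by
minimizing the estimate of $\norm{h_c}_1$ over the allowed $c$, which needs no
further queries.
\end{proof}

\subsection{The algorithm}

\begin{algorithm}[H]
\caption{Estimate by Elimination $(f,I_1,\dots,I_\ell,k,\eps)$}\label{alg:main}
\begin{algorithmic}[1]
\State Set $\gamma=\eps/4$, $\eta=\gamma^2/(192\ell^2)$ and
$m=\lceil\Gamma(k,\eta)/\eta^2\rceil$.
\State Set $\cC\gets\{S\subseteq[\ell]:|S|\le k\}$, $v\gets0$ and
$t=\lceil\log(40|\cC|)\rceil$.
\For{$t$ rounds, stopping early if $\cC=\emptyset$}
\State Draw $S_1,\dots,S_m$ independently and uniformly from $\cC$.
\State Obtain the estimates of Lemma~\ref{lem:sampling} with accuracy $\gamma$
and $\delta=1/(40t)$.
\State Replace $v$ by the maximum of $v$ and the estimates of the
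$\norm{\Av_{S_j}f}_1$.
\State Delete from $\cC$ every $S$ whose estimate of $\ub(S)$ is at most
$v+3\gamma$.
\EndFor
\State \Return $v$.
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Proposition~\ref{prop:estimate}]
Let $v^*=\max_{|S|\le k}\norm{\Av_Sf}_1$. Suppose first that all estimates are
accurate and that $\cC$ ends up empty. Clearly $v\le v^*+\gamma$. When a set $S$
is deleted, the first item of Lemma~\ref{lem:certificate} gives
$\norm{\Av_Sf}_1\le\ub(S)\le v+4\gamma$. Since $v$ never decreases and every set
is deleted, $v^*\le v+4\gamma$. So the output is within $\eps$ of $v^*$.

Next consider a single round. Let $S$ be uniform in the current pool $\cC$,
independently of $S_1,\dots,S_m$. This set is deleted unless one of the
following occurs.
\begin{itemize}
\item Some estimate in this round is inaccurate. This has probability at most
$1/40$.
\item $\norm{\Av_Sf}_1>\max_j\norm{\Av_{S_j}f}_1$. By symmetry, this has
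probability at most $1/(m+1)\le1/8$.
\item $\ub(S)>\norm{\Av_Sf}_1+\gamma$. Since $\ell\sqrt{3\eta}=\gamma/8$,
Lemma~\ref{lem:certificate} and Markov's inequality bound this probability by
$1/8$.
\end{itemize}
Thus each round at least halves the size of $\cC$ in expectation, whatever
happened earlier. After $t$ rounds, $\cC$ is nonempty with probability at most
$1/40$. The probability that some estimate in some round is inaccurate is also
at most $1/40$.

There are $t=O(k\log(2\ell))$ rounds, each with $\poly(\ell,m,1/\eps,\log t)$
queries. Substituting the value of $m$ gives the stated bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose the parts as in Lemma~\ref{lem:parts} with accuracy $\eps/2$. Run
Algorithm~\ref{alg:main} with accuracy $\eps$, and output $(1-v)/2$. With
probability at least $9/10$, the output is within $\eps/2$ of $d^*$, and $d^*$
is within $\eps/2$ of $\dist(f,\junta)$. Since $\ell=\poly(k/\eps)$, the number
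of queries is $\exp(O(k^{1/4}\log^4(k/\eps)))$.
\end{proof}

\section{Trading tolerance for queries}\label{sec:tradeoff}

Blais et al.~\cite{BCELR16} obtain their tradeoff by looking at a random
$\rho$-fraction of the parts. We use the same idea, in the form of a partition
of the parts into about $1/\rho$ blocks, and run Algorithm~\ref{alg:main} inside
each block.

\begin{proof}[Proof of Theorem~\ref{thm:tradeoff}]
Increasing $\rho$ only makes the task harder, so we may assume
$1/k\le\rho\le1$. Let $r=\lfloor1/\rho\rfloor\le k$. Choose the parts as in
Lemma~\ref{lem:parts} with accuracy $\eps/4$, and let $S^*$ attain $d^*$. Place
each $i\in[\ell]$ independently in one of the blocks $B_1,\dots,B_r$, chosen
uniformly. By a Chernoff bound there is an integer $k_0=O(\rho k+\log(2k))$ such
that, with probability at least $19/20$, $|S^*\cap B_b|\le k_0$ for all $b$.

Write $\bar B_b=[\ell]\setminus B_b$. For $0\le j\le k_0$ define
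\[
  \Delta_b(j)=\min_{S\subseteq B_b,\ |S|\le j}d(S\cup\bar B_b),
  \qquad
  \Delta=\min\Big\{\sum_{b=1}^r\Delta_b(j_b):\
  0\le j_b\le k_0,\ \sum_bj_b\le k\Big\}.
\]
Proposition~\ref{prop:estimate}, applied to the parts $(I_i)_{i\in B_b}$ alone,
estimates $\Delta_b(j)$. (If $j=0$ or $B_b$ is empty, there is a single
candidate, which is estimated directly.) Taking medians of $O(\log(2k))$ runs,
we obtain all $\Delta_b(j)$ to within $\eps/(16r)$ with probability at least
$19/20$. This gives $\Delta$ to within $\eps/16$. The algorithm accepts if its
estimate of $\Delta$ is at most $\eps/4$. It makes
\[
  \exp\big(O(k_0^{1/4}\log^4(k/\eps))\big)
  \le\exp\big(O((1+\rho k)^{1/4}\log^5(k/\eps))\big)
\]
queries. With probability at least $17/20$, the parts, the blocks and the
estimates all behave as stated. We assume this from now on.

\paragraph{Completeness.}
Suppose $\dist(f,\junta)\le\rho\eps/16$, and take $j_b=|S^*\cap B_b|$. Then
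$\Delta_b(j_b)\le d(S^*\cup\bar B_b)\le d^*\le\rho\eps/16$ for every $b$. Hence
$\Delta\le\eps/16$, and the algorithm accepts.

\paragraph{Soundness.}
Suppose $\dist(f,\junta)>\eps$, so that $d^*>3\eps/4$. Let the sets
$S_b\subseteq B_b$ attain $\Delta$, and let $S$ be their union. Then $|S|\le k$.
By~\eqref{eq:influence} and a union bound,
\[
  2d^*\le2d(S)\le\Pr_{T\sim\mu_f}[T\not\subseteq S]
  \le\sum_b\Pr_{T\sim\mu_f}[T\not\subseteq S_b\cup\bar B_b]\le4\Delta .
\]
Thus $\Delta>3\eps/8$, the estimate exceeds $\eps/4$, and the algorithm rejects.
\end{proof}

\end{document}
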